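# Gaussian fluctuations for Euclidean bipartite matching in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_n,Q_n$ be the empirical measures of two independent samples of size $n$ from the same law. Assume that this law has a density bounded above and below on a convex body in $\mathbb R^d$, $d\ge5$. We prove that $W_p^p(P_n,Q_n)$ is asymptotically normal for every $p\ge1$, with a polynomial rate. For Lipschitz densities its variance is $n^{-1-2p/d}$ up to logarithmic factors. In particular, the length of the optimal bipartite matching of uniform points in the cube satisfies a central limit theorem. For $1\le p\le2$ the normal approximation holds uniformly over all pairs of such laws, whether equal, close or far apart.

## 1. Introduction

Fix a compact convex set $\Omega_0\subset\mathbb R^d$ with nonempty interior, and $\lambda\ge1$. Let $\mathcal P$ be the set of probability measures on $\Omega_0$ with density in $[1/\lambda,\lambda]$. For $P,Q\in\mathcal P$, take independent points $X_1,\dots,X_n\sim P$ and $Y_1,\dots,Y_n\sim Q$, and put
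$$T_n=W_p^p(P_n,Q_n)=\min_{\pi\in S_n}\frac1n\sum_{i=1}^n|X_i-Y_{\pi(i)}|^p .$$

### Previous results

For $p>1$, del Barrio, González-Sanz and Loubes [3], extending [4], proved that $\sqrt n(T_n-\mathbb ET_n)$ has a Gaussian limit. That limit is zero when $P=Q$. This is the null hypothesis of two-sample testing, and it is also the classical matching problem of Ajtai, Komlós and Tusnády [1]. Limit laws under the null are listed as an open problem in the survey [5]. For continuous laws in dimension $d\ge2$, the following is known.

* **Mean.** For uniform points in the cube and $d\ge3$, $n^{p/d}\,\mathbb ET_n$ converges [8, 16].
* **Variance.** The Poincaré inequality gives $\operatorname{Var}T_n\le Cn^{-1-2p/d+2/d}$ for uniform points, $d\ge3$ and $p\le2$. Goldman, Koch and Trevisan [15], building on [7], proved this bound up to logarithms for $p\ge2$ on the torus.
* **Limit laws.** Feng and Mordant [11] ($d=2,3,4$) and Feng [10] ($d\ge5$) treated the *one-sample* statistic $W_2^2(P_n,P)$ for the *uniform law on the torus*. The limit is non-Gaussian for $d=2,3$ and Gaussian for $d\ge4$. For $d\ge5$ the variance has order $n^{-1-4/d}$.

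The proof in [10] differentiates the semi-discrete problem with respect to the masses and studies the resulting graph Laplacian. The bipartite cost is piecewise linear in the masses and has no such Laplacian. To my knowledge, no nondegenerate limit law for $T_n$ with $P=Q$ was known for any $d\ge2$ and any $p$. (The assignment problem with independent costs is treated in [20].)

### New results

Let $\Phi$ be the standard normal distribution function, and
$$\mathrm d_n(P,Q)=\sup_t\left|\mathbb P\Big(\frac{T_n-\mathbb ET_n}{\sqrt{\operatorname{Var}T_n}}\le t\Big)-\Phi(t)\right| .$$
Throughout, $n$ is large, and constants $c,C$ depend only on $d,p,\Omega_0,\lambda$.

**Theorem 1.** *Let $d\ge5$, $p\ge1$ and $P=Q\in\mathcal P$. Then*
$$\mathrm d_n(P,P)\le(\log n)^C\,n^{-\frac{d-4}{5d}},\qquad \operatorname{Var}T_n\ge(\log n)^{-C}\,n^{-1-2p/d}.$$
*If the density is Lipschitz on $\Omega_0$, then also*
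$$\operatorname{Var}T_n\le(\log n)^C\,n^{-1-2p/d},$$
*where the constants may now depend on its Lipschitz constant.*

For example, the total length of the optimal bipartite matching in $[0,1]^d$ is asymptotically normal, with variance $n^{1-2/d}$ up to logarithms.

**Theorem 2.** *Let $d\ge5$ and $1\le p\le2$. Then*
$$\sup_{P,Q\in\mathcal P}\mathrm d_n(P,Q)\le(\log n)^C\,n^{-\frac{d^2-4d-4}{5d^2}}\longrightarrow0 .$$

Theorem 2 covers the null, local alternatives and fixed alternatives at once. Both theorems include the cost $p=1$, which is not strictly convex and has a non-Gaussian null limit on the line [2].

I do not treat $d\le4$, unequal sample sizes or the one-sample statistic. I also do not prove that the rescaled variance converges.

### Method

Condition on some of the points, and let $H$ be the kernel describing the interaction between two of the $m$ remaining points of one sample. We bound $H$ from both sides.

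1. An exchange argument shows that $H$ is positive semidefinite. This is the tree-metric property from discrete convex analysis [19]; see [9] for a related convexity of expected values.
2. The cost is semiconcave in the positions of the points. Moving all $m$ points along one vector field, in the manner of Mermin–Wagner arguments [21], then bounds $H$ above by $1/m$ times an inverse elliptic operator.

This replaces a Green function estimate, and it needs no local stability of the optimal matching. A martingale argument finishes the proof, as in [10] and in the spirit of second-order Poincaré inequalities [6].

## 2. Notation and standard tools

We assume $d\ge5$ and one of two hypotheses:

* **(N)** $P=Q$ and $p\ge1$;
* **(U)** $P,Q\in\mathcal P$ are arbitrary and $1\le p\le2$.

Write $a\preceq b$ for $a\le(\log n)^Cb$.

Dilate space by $L=n^{1/d}$ and keep the names $P,Q,X_i,Y_i$. The domain is now $\Omega=L\Omega_0$, and both densities are comparable to $1/n$. Put $Z=(Z_1,\dots,Z_{2n})=(X_1,\dots,X_n,Y_1,\dots,Y_n)$, let $\mu_i\in\{P,Q\}$ be the law of $Z_i$, and set
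$$F(Z)=\min_\pi\sum_i|X_i-Y_{\pi(i)}|^p=n^{1+p/d}\,T_n,\qquad\sigma^2=\operatorname{Var}F .$$
Let $\pi$ be an optimal permutation, chosen uniformly in case of ties, and put $e_i=|X_i-Y_{\pi(i)}|$.

### The scale $\delta$

For $Z\in\Omega^{2n}$ define
$$\delta=\log n+W_\infty(P_n,P)+W_\infty(Q_n,Q).$$
We write $a\lesssim b$ if $a\le C\delta^Cb$ for every configuration. We use three elementary facts.

* **(D1)** Each point of $\Omega$ is within $\delta$ of a point of each sample. A ball of radius $r$ contains at most $C(r+\delta)^d$ sample points.
* **(D2)** Under (N), some permutation $\pi'$ satisfies $|X_i-Y_{\pi'(i)}|\le\delta$ for all $i$.
* **(D3)** Moving one point within $\Omega$ multiplies $\delta$ by at most $4$. Indeed, by (D1) its old and new positions are joined by a chain of distinct points of its sample with steps at most $3\delta$. Shift each point of the chain to the next position.

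García Trillos and Slepčev [13, Theorem 1.1] proved that for every $K$, in our units, $W_\infty(P_n,P)\le C_K(\log n)^{1/d}$ outside an event of probability $O(n^{-K})$. The constants depend only on $K,\Omega_0,\lambda$. Hence $\delta\le2\log n$ *with overwhelming probability* (w.o.p.), meaning outside an event of probability $O(n^{-K})$ for every $K$.

All quantities to which we apply this are bounded by $n^C$. A bound $\lesssim$ therefore gives a bound $\preceq$ for expectations, and w.o.p. for conditional expectations. For example, $\mathbb EF\preceq n$ under (N), by (D2).

### Potentials and interaction kernels

Norms and inner products of functions of the $i$-th point are taken in $L^2(\mu_i)$. Let $\psi_i(x)$ be the value of $F$ when $Z_i$ is replaced by $x$, minus its $\mu_i$-mean in $x$. Put
$$v=\max_i\mathbb E\|\psi_i\|^2 .$$

Let $I$ be a set of indices, whose points we call *revealed*. For distinct $i,j\notin I$, let $\psi_i^I=\mathbb E[\psi_i\mid Z_I]$. Let $H^I_{ij}(x,y)$ be $\mathbb E[F\mid Z_I,Z_i=x,Z_j=y]$, centred in both $x$ and $y$. We also view $H^I_{ij}$ as an operator from $L^2(\mu_j)$ to $L^2(\mu_i)$. Let $m_i=m_i(I)$ be the number of unrevealed points in the sample containing $Z_i$.

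By definition,
$$\psi_i^{I\cup\{j\}}-\psi_i^I=H^I_{ij}(\cdot,Z_j).\tag{2.1}$$
The Hoeffding decomposition and the Efron–Stein inequality give
$$n\|\mathbb E\psi_i\|^2\le\sigma^2,\qquad\tbinom n2\|H^\emptyset_{12}\|_{HS}^2\le\sigma^2,\qquad\sigma^2\le2nv.\tag{2.2}$$
For every $Z_I$-measurable orthogonal projection $T$ on $L^2(\mu_i)$,
$$\mathbb E\|TH^I_{ij}\|_{HS}^2\le\frac2{m_j}\,\mathbb E\|T\psi_i\|^2.\tag{2.3}$$
This is Bessel's inequality. As $k\notin I\cup\{i\}$ ranges over the sample of $j$, the functions $TH^I_{ik}(\cdot,Z_k)$ are orthogonal components of $T\psi_i$. They have equal norms, and there are at least $m_j/2$ of them.

### Cells and vector fields

Let $\mathcal D_r$ be the Voronoi partition of $\Omega$ generated by a maximal $r$-separated subset. Its cells are convex, have diameter at most $2r$, and have volume comparable to $\min(r,L)^d$. For $r>\operatorname{diam}\Omega$ the only cell is $\Omega$. Let $\Pi_r$ denote conditional expectation on $\mathcal D_r$ in $L^2(\mu_i)$.

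On a cell $D$, integration along segments gives [14, proof of Lemma 7.16]
$$f(y)-\frac1{|D|}\int_Df=\int_D\Gamma_D(y,x)\cdot\nabla f(x)\,dx,\qquad|\Gamma_D(y,x)|\le C|x-y|^{1-d}.\tag{2.4}$$
In particular, the $L^1$ and $L^2$ Poincaré inequalities hold on $D$ with constant $Cr$. For $w\ge0$ define
$$k_D(w)=\sup_{y\in D}\int_Dw(x)|x-y|^{2-d}\,dx .$$
We say that a vector field $b$ *represents* $g\in L^2(\mu_i)$ if $\int gf\,d\mu_i=\int b\cdot\nabla f\,d\mu_i$ for all smooth $f$.

**Lemma 2.1.** *Every mean-zero $g$ supported in a cell $D$ is represented by a field $b$, supported in $D$, such that for all $w\ge0$*
$$|b(x)|\le C\int_D|g(y)||x-y|^{1-d}dy,\qquad\int w|b|^2d\mu_i\le Ck_D(w)\|g\|^2 .$$

*Proof.* Integrating (2.4) against $g\,d\mu_i$ gives $b$ and the first bound. Let $J$ be the operator on $L^2(D)$ with kernel $w(x)^{1/2}|x-y|^{1-d}$. The kernel of $JJ^*$ is at most $Cw(x)^{1/2}|x-x'|^{2-d}w(x')^{1/2}$. Schur's test with the function $w^{1/2}$ gives $\|J\|^2\le Ck_D(w)$. ∎

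## 3. Deterministic estimates

### Positivity

**Lemma 3.1.** *Fix all but two rows of a real $N\times N$ cost matrix. Let $f(u,u')$ be the optimal assignment cost when the remaining rows are $u,u'\in\mathbb R^N$. Then $f$ is conditionally positive semidefinite: $\iint f\,d\alpha\,d\alpha\ge0$ for every compactly supported signed measure $\alpha$ of total mass zero.*

*Proof.* Superpose optimal assignments for $(u,u')$ and $(s,t)$, treating these four rows as distinct vertices. All other vertices have degree two. The alternating path that starts at $u'$ enters rows along edges of the second assignment, so it ends at $s$ or $t$. Exchanging the two assignments along this path gives
$$f(u,u')+f(s,t)\ge\min\{f(u,s)+f(u',t),\ f(u,t)+f(u',s)\}.$$
Fix $t$ and put $k(u,u')=f(u,u')-f(u,t)-f(u',t)+f(t,t)$. The inequality becomes
$$k(u,u')\ge\min\{k(u,s),k(u',s)\}.$$
Taking $s=t$ shows that $k\ge0$. For each $\tau\ge0$, the relation $k(u,u')>\tau$ is symmetric and transitive. On any finite set, its indicator is thus a sum of kernels $1_E\otimes1_E$. Hence $k=\int_0^\infty1_{\{k>\tau\}}d\tau$ is positive semidefinite. The claim follows by continuity of $f$. ∎

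### The potential

We state the next estimates for $\psi=\psi_1$. By symmetry they hold for every $\psi_i$. We have
$$\psi(x)=\min_j\big(|x-Y_j|^p+R_j\big),$$
where, up to a common constant, $R_j$ is the optimal cost of matching $X_2,\dots,X_n$ to $\{Y_k:k\ne j\}$. Let $\ell(x)$ be the largest value of $|x-Y_j|$ among minimizing indices $j$. Then $|\nabla\psi|\le p\ell^{p-1}$ almost everywhere. Put $a_i=\psi(X_i)$.

**Lemma 3.2.** *For all $i$,*
$$a_i=e_i^p+R_{\pi(i)}.\tag{3.1}$$
*As a consequence, for every $x\in\Omega$ there is an index $i$ with*
$$|X_i-x|\le3\delta,\qquad\ell(x)^{p-1}\le3p\,(e_i+3\delta)^{p-1}.\tag{3.2}$$

*Proof.* The case $i=1$ of (3.1) is clear. For $i\ge2$, give the arc $\pi(i)\to j$ the length $|X_i-Y_j|^p-e_i^p$. There is no negative cycle, because $\pi$ is optimal. A matching of $X_2,\dots,X_n$ that omits $Y_j$ differs from $\pi$ by a path from $j$ to $\pi(1)$ and some cycles. So $R_j-R_{\pi(1)}$ is the shortest-path distance from $j$ to $\pi(1)$. The triangle inequality gives $R_{\pi(i)}\le|X_i-Y_j|^p-e_i^p+R_j$ for all $j$, which is (3.1).

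For (3.2), write $\ell=\ell(x)=|x-Y_j|$ with $j$ minimizing. If $\ell<2\delta$, use (D1). Otherwise choose $X_i$ within $\delta$ of the point of $[x,Y_j]$ at distance $2\delta$ from $x$. Then
$$\delta\ell^{p-1}\le\ell^p-(\ell-\delta)^p\le\psi(x)-a_i\le(e_i+3\delta)^p-e_i^p\le3p\delta(e_i+3\delta)^{p-1}.\qquad∎$$

Let $G_i=\max\{(e_k+\delta)^{p-1}:|X_k-X_i|\le6\delta\}$. By (3.2) and (D1), for $s=1,2,3$,
$$\psi\text{ is }CG_i\text{-Lipschitz on }B(X_i,3\delta)\cap\Omega,\qquad\sum_iG_i^s\lesssim\sum_i(1+e_i^{sp}).\tag{3.3}$$

The next lemma uses test functions from Moser's method for elliptic equations.

**Lemma 3.3.** *Assume (N).*

*(a) $\displaystyle\sum_ie_i^{3p}+\int_\Omega\psi^2|\nabla\psi|\,dx\lesssim n(1+\|\psi\|^2)$.*

*(b) If $p>2$, then $\sup_\Omega\ell^p\le\operatorname{osc}_\Omega\psi\lesssim L$ and $k_\Omega(\ell^{p-2})\lesssim L^2$.*

*Proof.* By (3.1) and (D2),
$$R_{\pi(i)}=a_i-e_i^p,\qquad R_{\pi'(i)}\ge a_i-\delta^p.\tag{3.4}$$
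Both $\pi$ and $\pi'$ are permutations. So for every nondecreasing $\varphi$,
$$\sum_i\big[\varphi(a_i)-\varphi(a_i-e_i^p)\big]\le\sum_i\big[\varphi(a_i)-\varphi(a_i-\delta^p)\big].\tag{3.5}$$

(a) Take $\varphi(t)=t^3$. For $t\ge0$, $a^3-(a-t)^3$ is comparable to $t(a^2+t^2)$. Hence
$$\sum_i\big(e_i^pa_i^2+e_i^{3p}\big)\lesssim n+\sum_ia_i^2 .$$
Averaging over $B(X_i,1)\cap\Omega$ and using (3.3) gives $\sum a_i^2\lesssim\int_\Omega\psi^2dx+\sum(1+e_i^{2p})$. Young's inequality absorbs the terms $e_i^{2p}$. So $\sum a_i^2$, $\sum e_i^pa_i^2$ and $\sum e_i^{3p}$ are all $\lesssim n(1+\|\psi\|^2)$. Finally, (3.2) and (3.3) give
$$\int_\Omega\psi^2|\nabla\psi|\,dx\lesssim\sum_i(1+e_i^p)(a_i^2+G_i^2)\lesssim n(1+\|\psi\|^2).$$

(b) Let $M=\operatorname{osc}_\Omega\psi$. Since $\psi(Y_j)\le R_j$, we have $\ell^p\le M$. Thus $e_i^p\le M$ and $|\nabla\psi|\le pM^{1-1/p}$.

To bound $M$, we may assume $M\ge\delta^{3p}$. Let $\theta=\pm\delta^2/M$, let $t_0$ be a median of $\psi$ on $\Omega$, and set $u=\exp(\theta(\psi-t_0))$. On balls of radius $3\delta$, the function $u$ varies by a bounded factor.

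Apply (3.5) with $\varphi(t)=\exp(\theta t)/\theta$. Since $|\theta|e_i^p\le\delta^2$ and $|\theta|\delta^p\le1$, we obtain $\sum u(X_i)e_i^p\lesssim\sum u(X_i)$. The Poincaré inequality, (3.2) and (D1) now give
$$\int_\Omega|u-1|\le CL\int_\Omega|\nabla u|\lesssim\frac LM\sum_iu(X_i)(1+e_i^p)\lesssim\frac LM\int_\Omega u .$$
If $M>C\delta^CL$ with $C$ large, this forces $\int_\Omega u\le2|\Omega|\le Cn$. But for one of the two signs of $\theta$ we have $\max u\ge\exp(\delta^2/2)$, and so $\int_\Omega u\ge c\exp((\log n)^2/2)$. This is a contradiction. Hence $M\lesssim L$.

Now fix $y\in\Omega$. Put $s_0=M^{1/p}+\delta$, $\chi(x)=(|x-y|+s_0)^{2-d}$ and $s_i=|X_i-y|+s_0$. Evaluating $\sum_j\chi(Y_j)R_j$ in the two ways given by (3.4) yields
$$\sum_i\chi(Y_{\pi(i)})e_i^p\le\delta^p\sum_j\chi(Y_j)+\sum_ia_i\big[\chi(Y_{\pi(i)})-\chi(Y_{\pi'(i)})\big].$$
All edges involved have length at most $s_0$, and $|a_i|\le M$. Therefore
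$$\sum_is_i^{2-d}e_i^p\le C\sum_is_i^{2-d}\Big(\delta^p+\frac M{s_i}(e_i+\delta)\Big).$$
Young's inequality, with conjugate exponent $p'=p/(p-1)<2$, and (D1) give
$$\sum_is_i^{2-d}e_i^p\le C\sum_is_i^{2-d}\big(\delta^p+(M/s_i)^{p'}\big)\lesssim L^2 .$$
By (3.2), the integral of $\ell(x)^{p-2}|x-y|^{2-d}$ over $|x-y|>s_0$ is then $\lesssim L^2$. The integral over $|x-y|\le s_0$ is at most $Cs_0^p\lesssim L$. ∎

Define
$$\Lambda_1(x,Z_2,\dots,Z_{2n})=C_0\Big(1+\ell(x)^{(p-2)_+}+\sum_j\frac{1_{\{|x-Y_j|\le1\}}}{|x-Y_j|}\Big),$$
where $C_0$ is a large constant, and define $\Lambda_i$ symmetrically. Under either (N) or (U), as functions of the $i$-th point,
$$\sup_\Omega|\nabla\psi_i|\lesssim L,\qquad\sup_\Omega|\psi_i|\lesssim L^2,\qquad k_\Omega(\Lambda_i)\lesssim L^2.\tag{3.6}$$
For $p\le2$ this uses only $\ell\le CL$, and for $p>2$ it uses Lemma 3.3(b). The $j$-th singular term contributes at most $C(1+|Y_j-y|)^{2-d}$ to the integral defining $k_\Omega$. These contributions sum to $\lesssim L^2$ by (D1).

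## 4. The bound on the interaction kernel

For every $p\ge1$ and $|b|\le2$,
$$|z+b|^p+|z-b|^p-2|z|^p\le C(1+|z|^{p-2})|b|^2 .$$
This is Taylor's formula when $|b|\le|z|/2$. Otherwise the left side is at most $C|b|^p$, which suffices. Using the optimal matching for $Z$ as a competitor, we obtain, whenever all $|U_i|\le1$,
$$F(Z+U)+F(Z-U)-2F(Z)\le\sum_i\Lambda_i(Z)|U_i|^2.\tag{4.1}$$

**Smoothing.** Let $\xi_1,\dots,\xi_{2n}$ be i.i.d. with a smooth density supported in $\Omega$. Put
$$Z^\eta=(1-\eta)Z+\eta\xi,\qquad F^\eta(Z)=\mathbb E_\xi F(Z^\eta),\qquad\Lambda_i^\eta(Z)=\mathbb E_\xi\Lambda_i(Z^\eta).$$
Fix $\eta>0$ so small that passing from $Z$ to $Z^\eta$ changes each point, and the value of $F$, by at most $2^{-n}$. The function $F^\eta$ is smooth. By Lemma 3.1, it is conditionally positive semidefinite in any two points of the same sample.

Whenever we use derivatives of $H^I_{ij}$, we form it from $F^\eta$. This changes the kernel by $O(2^{-n})$ uniformly, which affects none of the resulting estimates.

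By (4.1), the matrix $S=\operatorname{diag}(\Lambda_i^\eta\,\mathrm{Id})-D^2F^\eta$ is positive semidefinite on $\Omega^{2n}$. Let
$$w_i=\operatorname{tr}S_{ii}=d\Lambda_i^\eta-\Delta_iF^\eta\ \ge0,$$
viewed as a function of the $i$-th point.

**Lemma 4.1.** *We have $k_\Omega(w_i)\lesssim L^2$ and $\int w_i\,d\mu_i\lesssim1$. Under (N), for $r\ge1$,*
$$\sum_{D\in\mathcal D_r}k_D(w_i)^3\lesssim rn(1+\|\psi_i\|^2).\tag{4.2}$$

*Proof.* Take $i=1$. For a convex set $E$ and a smooth function $f$, integration by parts gives
$$\Big|\int_E\Delta f\,|x-y|^{2-d}dx\Big|\le C\sup_E|\nabla f|\,\Big(\int_E|x-y|^{1-d}dx+\int_{\partial E}|x-y|^{2-d}d\mathcal H^{d-1}\Big).$$
By convexity, $\mathcal H^{d-1}(\partial E\cap B(y,t))\le Ct^{d-1}$. So the last bracket is at most $CL$ for $E=\Omega$, and at most $C(1+\operatorname{dist}(y,E))^{2-d}$ for $E\in\mathcal D_1$.

Take $E=\Omega$ and apply (3.6) to the configurations $Z^\eta$. This gives the first claim. The second follows because $\int_\Omega w\,dx\le CL^{d-2}k_\Omega(w)$.

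For $E\in\mathcal D_1$, let $\ell_E$ be the supremum of $\ell$ within distance $1$ of $E$ in $\Omega$, for the configuration $Z^\eta$. Put $\Theta_E=\mathbb E_\xi(1+\ell_E^{p-1})$. The display above and the definition of $\Lambda_1$ give
$$\int_Ew_1(x)|x-y|^{2-d}dx\lesssim\Theta_E\,(1+\operatorname{dist}(y,E))^{2-d}.$$
Sum over the cells $E$ that meet $D$, and apply Hölder's inequality. Since $d\ge5$, the sum of $(1+\operatorname{dist}(y,E))^{3(2-d)/2}$ over these cells is at most $Cr^{1/2}$. Hence
$$k_D(w_1)^3\lesssim r\sum_{E\cap D\ne\emptyset}\Theta_E^3 .$$
Each $E$ meets boundedly many $D$. By (3.2) and Lemma 3.3(a), $\sum_E\Theta_E^3\lesssim n(1+\|\psi_1\|^2)$. This proves (4.2). ∎

Let $w_i^I(x)=\mathbb E[w_i\mid Z_I,Z_i=x]$. For square-integrable vector fields $b,b'$, put
$$q_i^I(b)=\int w_i^I|b|^2d\mu_i,\qquad K^I_{ij}(b,b')=\mathbb E\big[b(Z_i)\cdot\nabla_i\nabla_jF^\eta\;b'(Z_j)\,\big|\,Z_I\big].$$
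If $b,b'$ represent $g,g'$, then $K^I_{ij}(b,b')=\langle g,H^I_{ij}g'\rangle$. The next lemma is the central estimate.

**Lemma 4.2.** *If $i,j$ belong to the same sample, then*
$$0\le K^I_{ij}(b,b)\le\frac{2q_i^I(b)}{m_i}.\tag{4.3}$$
*For all distinct $i,j\notin I$,*
$$K^I_{ij}(b,b')^2\le\frac{4\,q_i^I(b)\,q_j^I(b')}{m_im_j}.\tag{4.4}$$

*Proof.* By density we may assume that the fields are bounded. Apply conditional positivity to the measure $t^{-1}\big((\mathrm{id}+tb)_\#\mu_i-\mu_i\big)$ and let $t\to0$. This gives the lower bound in (4.3).

Set $U_k=b(Z_k)$ for the unrevealed indices $k$ in the sample of $i$, and $U_k=0$ otherwise. Let $i'\ne i$ be such an index. By exchangeability,
$$0\le\mathbb E[U\cdot SU\mid Z_I]\le m_iq_i^I(b)-m_i(m_i-1)K^I_{ii'}(b,b)\le m_iq_i^I(b),$$
where the $K$ term is absent if $m_i=1$. This proves (4.3). Within one sample, (4.4) follows by Cauchy–Schwarz for the nonnegative form $K^I_{ij}$.

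If $j$ belongs to the other sample, define $U'$ from $b'$ in the same way. Then $\mathbb E[U\cdot SU'\mid Z_I]=-m_im_jK^I_{ij}(b,b')$. Cauchy–Schwarz for $S$ and the display give (4.4). ∎

**Proposition 4.3.** *Uniformly in $I,i,j$, w.o.p.,*
$$\|H^I_{ij}\|_{op}\preceq\frac{L^2}{\sqrt{m_im_j}},\qquad\|H^I_{ij}(\cdot,Z_j)\|^2\preceq\frac{L^4}{m_i}.$$

*Proof.* Since $k_\Omega$ is convex, Lemma 4.1 gives $k_\Omega(w_i^I)\preceq L^2$ w.o.p. The first bound follows from (4.4) and Lemma 2.1 with $D=\Omega$.

Write $H=H^I_{ij}$. If $i,j$ belong to the same sample, then $H$ is a positive semidefinite kernel. Hence $\|H(\cdot,y)\|^2\le\|H\|_{op}H(y,y)$. By (2.1) and (3.6), $H(Z_j,Z_j)\preceq L^2$ w.o.p. This gives the second bound.

For different samples, say $Z_i=X_1$ and $Z_j=Y_1$, we encode a change of $Y_1$ as a change of a row. Let $Y_1'$ be an independent copy of $Y_1$. Apply Lemma 3.1 with the $n+1$ columns $Y_1',Y_1,\dots,Y_n$ and the fixed rows of $X_2,\dots,X_n$. Consider the following further rows:

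* $u_x$, the row of costs of a point $x\in\Omega$;
* $s$, equal to $0$ in column $Y_1'$ and to $A$ elsewhere;
* $s'$, equal to $0$ in column $Y_1$ and to $A$ elsewhere.

Write $F(x;y)$ for the cost when $X_1=x$ and $Y_1=y$. By (3.6) and (D3), we can choose $A\lesssim L^2$ that exceeds the effect of moving one further point in any such configuration. Then $f(u_x,s)=F(x;Y_1)$ and $f(u_x,s')=F(x;Y_1')$.

Since $f$ is $1$-Lipschitz in each row for the supremum norm, $f(s,s)+f(s',s')-2f(s,s')\le2A$. For mean-zero $g$, Cauchy–Schwarz gives
$$\Big(\int g(x)\big[F(x;Y_1)-F(x;Y_1')\big]dP(x)\Big)^2\le2A\iint g(x)g(x')f(u_x,u_{x'})\,dP(x)dP(x').$$
Condition on $Z_I,Y_1,Y_1'$, use Cauchy–Schwarz again, and take the supremum over $\|g\|=1$. We get
$$\|H(\cdot,Y_1)-H(\cdot,Y_1')\|^2\le2\,\mathbb E[A\mid Z_I,Y_1,Y_1']\ \|H^+\|_{op}.$$
Here $H^+$ is a same-sample kernel for the problem of size $n+1$, with $m_i+1$ unrevealed points in the first sample. By the first bound, $\|H^+\|_{op}\preceq L^2/m_i$ w.o.p. Averaging over $Y_1'$ finishes the proof, since $H$ is centred. ∎

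## 5. The size of the potentials

**Proposition 5.1.**

*(a) Under (N), $v\preceq1+\|\mathbb E\psi_1\|^2$.*

*(b) Under (N) with a Lipschitz density, $v\preceq1$.*

*(c) Under (U), $nv\preceq\sigma^2+L^{4/d}(n+\mathbb EF)$.*

Call a triple $(I,i,j)$ *admissible* if $i,j$ belong to the same sample, or if one of the two samples is entirely unrevealed. Put $m=\min(m_i,m_j)$.

Fix $i$. Reveal the other sample one point at a time, and then the rest of the sample of $i$. Every step is admissible. By (2.1) and the orthogonality of martingale increments,
$$\mathbb E\|\psi_i\|^2\le\|\mathbb E\psi_i\|^2+\mathbb E\|(1-\Pi_r)\psi_i\|^2+\sum_{\text{steps}}\mathbb E\|\Pi_rH^I_{ij}\|_{HS}^2.\tag{5.1}$$
The sum of $1/m$ over the steps is $O(\log n)$. The point of the next lemma is that it has only one power of $m$ in the denominator.

**Lemma 5.2.** *Let $(I,i,j)$ be admissible, let $r\ge1$, and let $\kappa$ be deterministic. Let $T$ be a $Z_I$-measurable orthogonal projection on $L^2(\mu_j)$. Suppose that every $g'$ in its range is represented by a field $b'$ with $q_j^I(b')\le\kappa\|g'\|^2$. Then*
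$$\mathbb E\|\Pi_rH^I_{ij}T\|_{HS}^2\preceq\frac{\kappa\,r^{2-d}}m .$$

*Proof.* We may assume $r\le\operatorname{diam}\Omega$. For $D\in\mathcal D_r$, put $g_D=\mu_i(D)^{-1/2}(1_D-\mu_i(D))$. Lemma 2.1, applied on $\Omega$, represents $g_D$ by a deterministic field $b_D$ with
$$|b_D(x)|^2\le Cnr^d\,(r+\operatorname{dist}(x,D))^{2-2d}.$$
Thus $\sum_D|b_D|^2\le Cnr^{2-d}$. Lemma 4.1 gives $\sum_Dq_i^\emptyset(b_D)\preceq nr^{2-d}$.

The squared Hilbert–Schmidt norm equals $\sum_D\sup_{g'}\langle g_D,H^I_{ij}g'\rangle^2$, where $g'$ ranges over unit vectors in the range of $T$.

For different samples, $m_im_j=nm$. By (4.4), the $D$-th term is at most $4\kappa q_i^I(b_D)/(nm)$. Moreover $\mathbb Eq_i^I(b_D)=q_i^\emptyset(b_D)$.

For the same sample, Cauchy–Schwarz and (4.3) bound the $D$-th term by $2\kappa K^I_{ij}(b_D,b_D)/m$. We take the expectation before using (4.3) a second time:
$$\mathbb EK^I_{ij}(b_D,b_D)=K^\emptyset_{ij}(b_D,b_D)\le2q_i^\emptyset(b_D)/n .$$
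In both cases, summing over $D$ proves the lemma. ∎

*Proof of Proposition 5.1(c).* On the overwhelming event $k_\Omega(w_j^I)\preceq L^2$, let $T$ be the projection onto mean-zero functions. Otherwise let $T=0$. By Lemmas 2.1 and 5.2, the sum in (5.1) is $\preceq L^2r^{2-d}$. Since $2p-2\le p$, the Poincaré inequality gives
$$\mathbb E\|(1-\Pi_r)\psi_i\|^2\le Cr^2\,\mathbb E|\nabla_iF|^2\le Cr^2(1+\mathbb EF/n).$$
Take $r=L^{2/d}$ and use (2.2). ∎

*Proof of (a).* Let $t_D$ be a median of $\psi_i$ on a cell $D$. Use $|\psi_i-t_D|^3\le4|\psi_i^3-t_D^3|$, the $L^1$ Poincaré inequality for $\psi_i^3$, and Lemma 3.3(a). This gives
$$\mathbb E\int|(1-\Pi_r)\psi_i|^3dP\preceq r(1+v).\tag{5.2}$$

Let $A\ge1$ be a parameter, and let $1\le r\le2\operatorname{diam}\Omega$. Call $D\in\mathcal D_r$ *bad* if $k_D(w_j^I)>Ar^{d-2}$. Let $\mathcal B_r$ be the union of the bad cells; it is $Z_I$-measurable. The inequalities of Markov and Jensen, together with (4.2), give
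$$\mathbb EP(\mathcal B_r)\preceq A^{-3}r^{7-2d}(1+v)\le A^{-3}r^{-3}(1+v).$$
By Hölder's inequality and (5.2),
$$\mathbb E\|1_{\mathcal B_r}(1-\Pi_r)\psi_j\|^2\preceq A^{-1}(1+v).\tag{5.3}$$

Let $(I,i,j)$ be admissible, $H=H^I_{ij}$, and $1\le r\le\operatorname{diam}\Omega$. Split the projection $1-\Pi_{2r}$ into its parts on the good cells and on the bad cells. By Lemma 2.1, applied cell by cell, the good part satisfies the hypothesis of Lemma 5.2 with $\kappa=CAr^{d-2}$. For the bad part, use (5.3) and apply (2.3) to $H^I_{ji}=H^*$. We obtain
$$\mathbb E\|\Pi_rH(1-\Pi_{2r})\|_{HS}^2\preceq\frac{A+A^{-1}(1+v)}m.\tag{5.4}$$
The same bound holds for $H^*$. Also,
$$\|\Pi_rH\|_{HS}^2\le\|\Pi_rH(1-\Pi_{2r})\|_{HS}^2+\|\Pi_{2r}H^*\|_{HS}^2 .$$
Iterate this from $r=1$, alternating between $H$ and $H^*$. After $O(\log n)$ steps the partition is trivial, and the last term vanishes because $H$ is centred. So $\mathbb E\|\Pi_1H\|_{HS}^2$ also obeys the bound (5.4).

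Now (5.1) and (5.2), with $r=1$, give
$$v\le\|\mathbb E\psi_1\|^2+(\log n)^C\big[(1+v)^{2/3}+A+A^{-1}(1+v)\big].$$
Choose $A=4(\log n)^C$ and absorb the terms containing $v$ into the left side. ∎

*Proof of (b).* Let $g=\mathbb E\psi_1$, and let $\rho$ be the density of $P$, so that $|\nabla\rho|\le C\rho/L$. Bogovskii's theorem [12, Theorem III.3.1] provides a field $\zeta\in H_0^1(\Omega)$ with $-\operatorname{div}\zeta=\rho g$ and $\|\nabla\zeta\|_{L^2(dx)}\le C\|\rho g\|_{L^2(dx)}$. The constant is invariant under dilation. The field $b=\zeta/\rho$ represents $g$. By the Poincaré inequality, $\|\nabla b\|\le C\|g\|$.

Extend $b$ by zero, and let $b^*$ be the Hardy–Littlewood maximal function of $|\nabla b|$. Then $\|b^*\|\le C\|g\|$. Moreover, outside a null set [17],
$$|b(x)-b(y)|\le C|x-y|\,(b^*(x)+b^*(y)).$$
Put $h(z)=|z|^p$. All $2n$ points play the same role under (N), so
$$\|g\|^2=\mathbb E[b(X_1)\cdot\nabla_1F]=\frac1{2n}\,\mathbb E\sum_{i=1}^n\nabla h(X_i-Y_{\pi(i)})\cdot\big(b(X_i)-b(Y_{\pi(i)})\big).$$
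By Cauchy–Schwarz, the right side is at most $C(\mathbb Ee_1^{2p})^{1/2}\|g\|$. Lemma 3.3(a) then gives $\|g\|^2\le C\,\mathbb Ee_1^{2p}\preceq(1+v)^{2/3}$. Inserting this in (a) yields $v\preceq1$. ∎

## 6. The variance lower bound

**Proposition 6.1.** *Under (N) or (U), $n+\mathbb EF\preceq\sigma^2$.*

*Proof.* We show that putting two points of one sample close together raises the expected cost by a definite amount.

**Step 1: reduction.** Let $\mathcal E(t)$ be the expected cost when the first sample has law $P+t(Q-P)$ and the second has law $Q$. By Lemma 3.1, $\mathcal E''\ge0$ on $[0,1]$. Also $\mathcal E(1)\preceq n$. By (2.2),
$$|\mathcal E'(0)|=n\Big|\int\mathbb E\psi_1\,d(Q-P)\Big|\le Cn\|\mathbb E\psi_1\|\le C\sqrt n\,\sigma .$$
Hence $\mathbb EF\le\mathcal E(1)-\mathcal E'(0)\preceq n+\sigma^2$. It remains to prove $n\preceq\sigma^2$. For this we may assume $\sigma^2\le n$, and therefore $\mathbb EF\preceq n$.

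**Step 2: the gap to the second-best partner.** Let $\gamma(x)$ be the difference between the two smallest of the numbers $|x-Y_j|^p+R_j$. The function $\gamma$ is independent of $X_1$. We claim that
$$\mathbb E\gamma(X_1)\ge(\log n)^{-C}.\tag{6.1}$$

Choose a power $r$ of $\log n$ such that $r\ge2\log n$ and $\mathbb P(e_1>r)\le1/4$. Call $j$ *regular* if no other $Y_k$ lies within $r^{-2}$ of $Y_j$, and at most $r^{d+1}$ of them lie within $3r$. The probability that $|X_1-Y_j|\le r$ for some non-regular $j$ is at most $Cr^dr^{-2d}+o(1)=o(1)$.

Let $E_j$ be the set of $x\in\Omega\cap B(Y_j,r)$ at which $j$ is a minimizing index. Then
$$\mathbb P\Big(X_1\in\bigcup_{j\text{ regular}}E_j\Big)\ge\frac12.\tag{6.2}$$

*Case $p>1$.* For regular $j$, define on $B(Y_j,2r)$
$$u(x)=\min_{k\ne j}\frac{|x-Y_k|^p+R_k-|x-Y_j|^p-R_j}{(1+|Y_k-Y_j|)^{p-1}} .$$
On $E_j$ we have $0\le u\le\gamma$. For $h(z)=|z|^p$, the standard inequality
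$$|\nabla h(z)-\nabla h(z')|\ge c|z-z'|(|z|+|z'|)^{p-2}$$
and the regularity of $j$ give $r^{-C}\le|\nabla u|\le r^C$ almost everywhere. Each function in the minimum has Laplacian at most
$$\beta(x)=r^C+C\sum_{k:\,|Y_k-Y_j|\le3r}|x-Y_k|^{-1}.$$
A minimum of supersolutions is a supersolution, so $\Delta u\le\beta$ in distributions.

Let $\chi$ be a standard cutoff for $B(Y_j,r)$ in $B(Y_j,2r)$. For $t>0$, let $\tau=\min\{t,(t-u)_+\}$. Testing against $\chi\tau$ gives
$$\int\chi\,1_{\{0<u<t\}}|\nabla u|^2\le t\int\big(\chi\beta+|\nabla\chi||\nabla u|\big)\le r^Ct .$$
The set $\{u=0\}$ is null, since $\nabla u\ne0$ almost everywhere. Therefore $|E_j\cap\{\gamma<t\}|\le r^Ct$. Sum over the regular $j$ and compare with (6.2). For $t$ a sufficiently negative power of $r$, we get $\mathbb P(\gamma(X_1)\ge t)\ge1/4$. This proves (6.1).

*Case $p=1$.* By (6.2) and $|E_j|\le Cr^d$, the expected number of regular $j$ with $|E_j|\ge c$ is at least $cnr^{-d}$. Take such a $j$, and any $k\ne j$. Comparing volumes shows that some $x\in E_j$ has distance at least $1/r$ from the line through $Y_j$ and $Y_k$.

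Put $z=x-Y_j$ and $z'=Y_j-Y_k$. Their angle $\vartheta$ satisfies $\sin\vartheta\ge r^{-2}$. Since $j$ is minimizing at $x$,
$$|Y_j-Y_k|+R_k-R_j\ge|z|+|z'|-|z+z'|\ge\tfrac14\min(|z|,|z'|)\sin^2\vartheta\ge\tfrac14r^{-6}.$$
Hence $\gamma\ge r^{-7}$ on $B(Y_j,r^{-7})$. These balls are disjoint, and each meets $\Omega$ in volume at least $cr^{-7d}$. This proves (6.1).

**Step 3: from the gap to the variance.** Increase $R_{\pi(1)}$ by $\gamma(X_1)$, and let $\hat\psi$ be the function defined like $\psi$ from the new weights. Identity (3.1) still holds, with $a_1$ increased by $\gamma(X_1)$ and the other $a_i$ unchanged. So (3.2) and (3.3) also hold for $\hat\psi$. Weak duality and the definition of $\psi$ give
$$F(X_1,x,X_3,\dots)\ge F+\hat\psi(x)-a_2,\qquad F(x',X_2,X_3,\dots)=F+\psi(x')-a_1 .$$

Let $0<\varepsilon\le1$. For $i=1,2$, draw $X_i'$ from $P$ conditioned on the cell of $\mathcal D_\varepsilon$ that contains $X_i$. Adding the two relations and using (3.3), we get
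$$F(X_1,X_1',X_3,\dots)+F(X_2',X_2,X_3,\dots)-2F\ge\gamma(X_1)-C\varepsilon(G_1+G_2).$$
Each $X_i'$ has law $P$. The expectation of the left side is therefore
$$2\,\mathbb EH^\emptyset_{12}(X_1,X_1')=2\operatorname{tr}(\Pi_\varepsilon H^\emptyset_{12})\le C(n\varepsilon^{-d})^{1/2}\|H^\emptyset_{12}\|_{HS}.$$
By (3.3) and $\mathbb EF\preceq n$, we have $\mathbb EG_i\preceq1$. Choose $\varepsilon$ to be a sufficiently negative power of $\log n$. Then (6.1) gives $1/n\preceq\|H^\emptyset_{12}\|_{HS}^2$. By (2.2), $n\preceq\sigma^2$. ∎

## 7. Proof of Theorems 1 and 2

We have $\operatorname{Var}T_n=n^{-2-2p/d}\sigma^2$. The variance lower bound in Theorem 1 is Proposition 6.1. The upper bound follows from Proposition 5.1(b) and $\sigma^2\le2nv$. Propositions 5.1 and 6.1, with (2.2), also give
$$nv\preceq\sigma^2\ \text{ under (N)},\qquad nv\preceq L^{4/d}\sigma^2\ \text{ under (U)}.\tag{7.1}$$

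Relabel the points so that the two samples alternate, and let $I_k=\{1,\dots,k-1\}$. Then $F-\mathbb EF=\sum_kD_k$, where the martingale differences $D_k=\psi_k^{I_k}(Z_k)$ have conditional variances $V_k=\|\psi_k^{I_k}\|^2$. The theorem of Heyde and Brown [18] states that
$$\mathrm d_n\le C\left(\frac{\sum_k\mathbb ED_k^4+\operatorname{Var}\big(\sum_kV_k\big)}{\sigma^4}\right)^{1/5}.\tag{7.2}$$
By (3.6), $|D_k|\preceq L^2$ w.o.p. Hence $\sum_k\mathbb ED_k^4\preceq L^4\sigma^2\le2L^4nv$.

Fix $k$ and put $N_k=2n-k+1$. For $l<k$, let $J=I_k\setminus\{l\}$ and $H=H^J_{kl}$. Both $m_k(J)$ and $m_l(J)$ are at least $N_k/2$. By (2.1),
$$V_k-\|\psi_k^J\|^2=2\langle\psi_k^J,H(\cdot,Z_l)\rangle+\|H(\cdot,Z_l)\|^2 .$$
Proposition 4.3 and (2.3) give
$$\mathbb E\langle\psi_k^J,H(\cdot,Z_l)\rangle^2=\mathbb E\|H^*\psi_k^J\|^2\preceq\frac{L^4v}{N_k^2},\qquad\mathbb E\|H(\cdot,Z_l)\|^4\preceq\frac{L^4}{N_k}\cdot\frac v{N_k}.$$
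The exceptional events are negligible here, because $1\preceq\sigma^2/n\le2v$.

The quantity $\|\psi_k^J\|^2$ does not depend on $Z_l$. The Efron–Stein inequality therefore yields $\operatorname{Var}V_k\preceq L^4nv/N_k^2$. Summing standard deviations, and using $\sum_k1/N_k\le C\log n$, we obtain
$$\operatorname{Var}\Big(\sum_kV_k\Big)\preceq L^4nv .$$

Thus (7.2) gives $\mathrm d_n^5\preceq L^4nv/\sigma^4$. Using (7.1) and $n\preceq\sigma^2$, we conclude that
$$\mathrm d_n^5\preceq n^{-1+4/d}\ \text{ under (N)},\qquad\mathrm d_n^5\preceq n^{-1+4/d+4/d^2}\ \text{ under (U)}.$$
These bounds are uniform over $\mathcal P$. This proves both theorems. ∎
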